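# The state spaces of affine processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the diffusion coefficient of any affine Markov process, on any closed state space, has a normal form built from a Euclidean Jordan algebra and one of its representations. We deduce necessary and sufficient admissibility conditions for affine processes with jumps and killing on every closed convex set, and for affine diffusions on every closed set. We also determine all sets that carry a non-degenerate affine process. In particular, a proper convex cone does so if and only if it is symmetric.

## 1. Introduction

Mayerhofer [M1] showed that non-central Wishart laws obey a rank condition. He embedded them in an affine process and used the drift condition for such processes. The sharp rank condition was later proved in [LM] and [GMM]; see [M3] for symmetric cones. Behind this argument lies a general question, which goes back to Duffie, Filipović and Schachermayer [DFS, §12]:

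*Which sets carry affine processes, and which parameters are admissible on them?*

Previous answers prescribe the state space in advance, or restrict its dimension.

- With jumps, admissibility is known on $\mathbb R_+^m\times\mathbb R^n$ [DFS], on positive semidefinite matrices [CFMT], and on irreducible symmetric cones [CKMT].
- For diffusions, it is known in dimension two [GS] and on polyhedral and quadratic sets [SV].
- On general proper cones, [CKMT] gives necessary conditions, which are sufficient when there is no diffusion part. It also gives examples of diffusions on non-symmetric cones. Even homogeneous cones are listed as open in [M2].
- On compact sets the diffusion part vanishes [KL].

We answer the question for all convex sets and, for diffusions, for all closed sets. No Jordan structure is assumed: we derive it from the process.

### Setting

A *state space* is a closed subset $E$ of a finite-dimensional real vector space $V$ that spans $V$ affinely. An *affine process* on $E$, in the sense of [KST, CT], is a stochastically continuous, possibly killed, Markov process with
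$$\mathbb E_\xi\, e^{\nu(X_t)}=\Phi(t,\nu)\,e^{\langle\psi(t,\nu),\xi\rangle}$$
for all complex linear forms $\nu$ whose real part is bounded above on $E$.

A *parameter set* $(a,b,\gamma,K)$ assigns to each $\xi\in E$ a positive semidefinite form $a(\xi)$ on $V^*$, a vector $b(\xi)$, a number $\gamma(\xi)\ge0$ and a Lévy measure $K(\xi,\cdot)$, all affine in $\xi$. With $\chi(\zeta)=\zeta1_{|\zeta|\le1}$, put
$$\mathcal AF=\tfrac12\operatorname{tr}(aF'')+dF(b)-\gamma F+\int\big(F(\cdot+\zeta)-F-dF(\chi(\zeta))\big)K(\cdot,d\zeta).$$
By the regularity theorem of [KST, CT], every affine process has a parameter set with $\partial_t|_{t=0}\mathbb E_\xi e^{\nu(X_t)}=\mathcal Ae^{\nu}(\xi)$, and $\Phi,\psi$ solve the associated Riccati equations until $\Phi$ vanishes. A parameter set is *admissible* if it belongs to an affine process on $E$. The process is a *diffusion* if $\gamma=0$ and $K=0$.

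### The normal form

Let $J=\bigoplus_i J_i$ be a Euclidean Jordan algebra with unit $e$, closed cone of squares $J_+$ and inner product $\langle u,v\rangle=\operatorname{tr}(uv)$. The simple ideal $J_i$ has unit $e_i$, rank $n_i$ and Peirce constant $d_i$, with $d_i=0$ if $n_i=1$. Consider the following data, in which any of the spaces may be zero.

- A representation $\rho$ of $J$ by symmetric operators on a Euclidean space $H$. Thus $\rho$ is linear, $\rho(u^2)=\rho(u)^2$ and $\rho(e)=I$.
- An affine family $\Sigma(w)$, $w\in\mathbb R^l$, of symmetric operators on $H$ commuting with $\rho(J)$.
- A linear family $D_\eta$, $\eta\in\mathbb R^m$, of infinitesimal symmetries. Each $D=D_\eta$ acts on $J$ as a derivation and on $H$ as a skew operator commuting with all $\Sigma(w)$, and $[D,\rho(u)]=\rho(Du)$.
- An affine family $\Theta(x,z,w)$ of quadratic forms on $\mathbb R^m$.

Write $\xi=(x,z,w,y)\in J\times H\times\mathbb R^l\times\mathbb R^m$. We say that $a$ is in **Jordan form** if its value on the covector $(u,h,n,\eta)$ is
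$$4\langle x,u^2\rangle+4\langle z,\rho(u)h\rangle+\langle\Sigma(w)h,h\rangle+8\langle x,D_\eta u\rangle+8\langle z,D_\eta h\rangle+\Theta(x,z,w)[\eta].\tag{1}$$
Informally, $x$ is a Wishart coordinate, $z$ is conditionally Gaussian, $w$ has no Brownian part, and $y$ is an unconstrained coordinate like a log-price.

If $\Sigma(w)\ge0$ and $z=\Sigma(w)k$, define the *Schur complement* $s=s(\xi)\in J$ by
$$\langle s,u\rangle=\langle x,u\rangle-\langle\rho(u)\Sigma(w)k,k\rangle .$$
It does not depend on the choice of $k$. When $\Sigma=I$ it equals $x-Q(z)$, where $\langle Q(z),u\rangle=\langle\rho(u)z,z\rangle$. Put
$$S=\{\xi:\ \Sigma(w)\ge0,\ z\in\operatorname{ran}\Sigma(w),\ s\in J_+\},\qquad S(C)=\{\xi\in S: w\in C\}.$$
A *base* is a closed convex set $C\subset\mathbb R^l$ with non-empty interior such that $\Sigma>0$ on that interior.

For $\xi\in S$, let $r_i(\xi)$ be the rank of the $J_i$-component of $s$. Put $\mu_i(w)=\operatorname{rank}(\rho(e_i)\Sigma(w))/n_i$ and $\mu_i=\operatorname{rank}\rho(e_i)/n_i$. Define vectors in the $x$-direction by
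$$\kappa(\xi)=\sum_i\big(d_ir_i(\xi)+\mu_i(w)\big)e_i,\qquad \kappa_*=\sum_i\big(d_i(n_i-1)+\mu_i\big)e_i .$$

### Results

**Theorem 1 (structure).** For every affine process on every state space $E$, there are affine coordinates in which $a$ is in Jordan form and $\overline{\operatorname{conv}}\,E=S(C)$, where $C$ is a base containing no line.

**Theorem 2 (convex state spaces).** Let $E$ be convex. A parameter set is admissible if and only if the following hold.

1. In suitable affine coordinates, $a$ is in Jordan form and $E=S(C)$ for a base $C$.
2. Every $K(\xi,\cdot)$ is carried by the recession cone of $E$.
3. Whenever an affine function $\ell\ge0$ on $E$ vanishes at $\xi\in E$,
$$\int d\ell(\chi(\zeta))\,K(\xi,d\zeta)\le d\ell\big(b(\xi)-\kappa_*\big).$$

For diffusions, condition 3 says that $b-\kappa_*$ points into $E$.

An *inner normal* at $\xi\in E$ is a covector $dF(\xi)$, where $F$ is smooth near $\xi$ and $F|_E$ has a local minimum at $\xi$.

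**Theorem 3 (diffusions on arbitrary state spaces).** A parameter set $(a,b,0,0)$ on $E$ is admissible if and only if, in suitable affine coordinates, $a$ is in Jordan form and the following hold.

- **(T)** The flows of the affine vector fields $\xi\mapsto a(\xi)\nu$, $\nu\in V^*$, preserve $E$.
- **(D)** $\nu(b(\xi)-\kappa(\xi))\ge0$ for every $\xi\in E$ and every inner normal $\nu$ at $\xi$.

If $\overline{\operatorname{conv}}\,E$ contains no line, one can take $m=0$. Then (T) says that $E$ is a union of strata $\{\xi\in S: w=w_0,\ r(\xi)=r\}$.

In both theorems the process is determined by its parameters.

**Corollary 4.** A state space carries an affine process whose $a$ is positive definite at some point if and only if it is affinely isomorphic to
$$\{(x,z)\in J\times H:\ x-Q(z)\in J_+\}\times\mathbb R^m .$$
A proper convex cone has this property if and only if it is symmetric.

**Corollary 5.** Suppose $\overline{\operatorname{conv}}\,E$ contains no line. Then $E$ carries an affine diffusion with $a(\cdot)\nu\not\equiv0$ for all $\nu\neq0$ if and only if it is affinely isomorphic to
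$$\big\{(x,z):\ x-Q(z)\in J_+,\quad r_i\le\delta_i\ \ (i\in I),\quad \{i\notin I: r_i=n_i\}\in\Delta\big\}.$$
Here $I$ is a set of indices, $0\le\delta_i\le n_i-2$ are integers, and $\Delta$ is a non-empty family of subsets of $I^c$ closed under taking subsets. In the coordinates of Theorem 1, the $J_i$-component of $b(0)$ must equal $(d_i\delta_i+\mu_i)e_i$ for each $i\in I$.

**Examples.** For real symmetric $d\times d$ matrices and $H=0$ we get $\kappa_*=(d-1)I$, the drift condition used in [M1]. With $b=2pI$, the quantized case of Corollary 5 is $\operatorname{rank}\le2p$ with $2p\in\{1,\dots,d-2\}$. This is the discrete part of the non-central Gindikin set.

For $J=\mathbb R$, the set $S$ is the spectrahedron $\left(\begin{smallmatrix}x&z^\top\\ z&\Sigma(w)\end{smallmatrix}\right)\ge0$, with an arbitrary pencil $\Sigma$, and $\kappa_*=\dim H$. The dual Vinberg cone of [CKMT] is the case $\Sigma=\operatorname{diag}(w_1,w_2)$.

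We do not classify jump measures on non-convex sets, although Theorem 1 applies there.

**Sources of ideas.** The use of the maximum principle follows [CFMT, M1]. The vector $\kappa(\xi)$ evaluates explicitly the Stratonovich-type correction in the invariance criterion of [ABI]. The link between quadratic vector fields on tube domains and Jordan algebras is classical [KMO, Sa]; we prove directly what we need of it.

### Standard facts

We use the following facts from [FK, Chapters II–IV, VIII]. Write $L_u$ for multiplication by $u$.

**(J1)** A Jordan algebra is power-associative and satisfies $[L_u,L_{vh}]+[L_v,L_{hu}]+[L_h,L_{uv}]=0$. An idempotent splits it into eigenspaces $U_1\oplus U_{1/2}\oplus U_0$. Here $U_1$ is a subalgebra, $U_1U_0=0$, $U_{1/2}^2\subset U_1+U_0$, and $u\mapsto2L_u$ represents $U_1$ on $U_{1/2}$. A formally real unital Jordan algebra is Euclidean.

**(J2)** The cone $J_+$ is self-dual. Derivations of $J$ are skew. The operators $\exp L_v$ generate the identity component of the automorphism group of $J_+$. Its orbits in $J_+$ are the sets with prescribed ranks $(r_i)$. They are submanifolds, with normal space $J^0(s)=\{u:\langle s,u^2\rangle=0\}$ at $s$. The algebra $J^0(s)\cap J_i$ is zero if $r_i=n_i$. Otherwise it is simple, of rank $n_i-r_i$, with off-diagonal Peirce spaces of dimension $d_i$.

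**(J3)** For $u\in J_i$, $\operatorname{Tr}L_u=(1+\frac12d_i(n_i-1))\operatorname{tr}u$. In a unital representation of $J_i$ of dimension $N$, the element $u$ has trace $(N/n_i)\operatorname{tr}u$.

## 2. The minimum principle

For an affine process, $t^{-1}(\mathbb E_\xi F(X_t)-F(\xi))\to\mathcal AF(\xi)$ for all $F\in C_c^\infty(V)$. Indeed, regularity says that the compound Poisson laws with Lévy measures $t^{-1}\mathbb P_\xi(X_t-\xi\in\cdot)$ converge, and the convergence criterion for infinitely divisible laws [Sato, Theorem 8.7] applies. Hence admissible parameters satisfy

**(MP)** If $F\in C_c^\infty(V)$, $\xi\in E$ and $F(\xi)=\min_EF\le0$, then $\mathcal AF(\xi)\ge0$.

**Lemma 6.** (MP) implies (T).

*Proof.* Let $\nu=dF(\xi)$ be an inner normal, with $F(\xi)=0$. Choose a cutoff $\theta\ge0$, equal to $1$ near $\xi$, with $\theta F\ge0$ on $E$. For $M>0$, the function $F_M=\theta(1-e^{-MF})/M$ is non-negative on $E$ and at most $\theta F$ everywhere. At $\xi$ it has value $0$, differential $\nu$ and Hessian $F''-M\nu\otimes\nu$. So
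$$0\le\mathcal AF_M(\xi)\le\mathcal A(\theta F)(\xi)-\tfrac M2a(\xi)(\nu,\nu).$$
Letting $M\to\infty$ gives $a(\xi)\nu=0$. Thus every field in (T) is annihilated by every inner normal. Bony's theorem [B] says that a Lipschitz field orthogonal to the normals of all balls touching a closed set from outside has a flow preserving that set. This gives (T). ∎

Let $W$ be the space of affine functions on $V$. Since $a$ is affine,
$$fg:=\tfrac14a(df,dg)$$
is a commutative product on $W$. Juxtaposition of elements of $W$ always means this product, never the pointwise one. The vector field $Z_f=\frac14a(\cdot)df$ acts on $W$ as $L_f$, so its flow acts as $\exp(tL_f)$. Put
$$P=\{f\in W: f\ge0\text{ on }E\},\qquad U=P-P,$$
and let $\Omega$ be the interior of $P$ in $U$. The cone $P$ is closed and contains no line. The space $U$ consists of the affine functions that are constant along every line in $\overline{\operatorname{conv}}\,E$.

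In Sections 3 and 4 we prove the conclusion of Theorem 1 assuming only (T) and $a\ge0$ on $E$. These give
$$f^2\in P,\qquad WW\subset U,\qquad \exp(tL_f)P=P\qquad(f\in W,\ t\in\mathbb R).\tag{2}$$

## 3. The Jordan form

Let $\mathfrak g$ be the Lie algebra of the group of linear automorphisms of $U$ preserving $P$. Let $\mathfrak g_1$ consist of the symmetric bilinear maps $q:U\times U\to U$ with $q(u,\cdot)\in\mathfrak g$ for all $u$. By (2), the product of $U$ lies in $\mathfrak g_1$. For $A\in\mathfrak g$, so does
$$q_A(u,v)=(Au)v+u(Av)-A(uv),\qquad\text{since}\quad q_A(u,\cdot)=L_{Au}+[L_u,A].$$

For $p\in\Omega$ let $\varphi(p)=\int_{P^*}e^{-\lambda(p)}d\lambda$. The Hessian $g_p$ of $\log\varphi$ is an inner product on $U$, and $p^*=-d\log\varphi(p)$ is strictly positive on $P\setminus\{0\}$.

**Lemma 7.** Let $p\in\Omega$, $A\in\mathfrak g$ and $q\in\mathfrak g_1$.

- (a) $A$ is $g_p$-skew if and only if $Ap=0$.
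- (b) $g_p(q(p,u),v)=p^*(q(u,v))$. In particular, $q(p,\cdot)$ is $g_p$-symmetric.
- (c) If $q(p,p)=0$, then $q=0$.

*Proof.* From $\varphi(\exp(tA)p)=\exp(-t\operatorname{Tr}A)\varphi(p)$ we get $p^*(Ap)=\operatorname{Tr}A$. Differentiating in $p$ gives
$$g_p(Ap,v)=p^*(Av)=g_p(p,Av),$$
where the second equality is the first one applied to the identity operator. Taking $A=q(u,\cdot)$ proves (b).

If $A$ is skew, the display gives $Ap=0$. Conversely, $\exp(tA)$ is an isometry of the Hessian metric, so $A$ is skew if $Ap=0$. This proves (a).

In (c), $q(p,\cdot)$ is both skew and symmetric, hence zero. By (a), every $q(u,\cdot)$ is then skew. The tensor $g_p(q(u,v),h)$ is symmetric in $u,v$ and skew in $v,h$, so it vanishes. ∎

**Lemma 8.** $U$ is a Jordan algebra.

*Proof.* Fix $p\in\Omega$ and $A\in\mathfrak g$. By Lemma 7(b), $[L_p,q_A(p,\cdot)]$ is a skew element of $\mathfrak g$. So it kills $p$, that is, $p\,q_A(p,p)=q_A(p,p^2)$. Taking $A=L_u$ and expanding as an operator in $u$ gives
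$$L_{p^3}=L_{p^2}L_p+2L_pL_{p^2}-2L_p^3 .$$
Now apply Lemma 7(b) to $q_A$ with $A=L_p$ and with $A=L_{p^2}$. It shows that
$$L_{p^2}\qquad\text{and}\qquad L_{p^3}+[L_p,L_{p^2}]=3L_pL_{p^2}-2L_p^3$$
are symmetric. Hence $L_p$, $L_{p^2}$ and their product are all symmetric, so $[L_p,L_{p^2}]=0$. This polynomial identity extends from $\Omega$ to $U$. ∎

We now decompose $W$.

**The algebra $J$.** Let $N=\{u\in U:u^2=0\}$. It contains the constants, and $NW=0$ by Cauchy–Schwarz. Fix $p\in\Omega$. Since $g_p(pu,v)=p^*(uv)$, the operator $L=L_p$ on $U$ is diagonalizable, with non-negative eigenvalues and kernel $N$.

Choose a polynomial $\pi$ with $\pi(0)=0$ and $\pi(t)=1/t$ at the non-zero eigenvalues. Put $e=\pi(L)p$. Power-associativity gives $e^2=L\pi(L)^2p=e$. Also $n:=p-ep\in N$, so $p_1:=ep$ lies in $J:=U_1(e)$. Since $pU_0(e)=p_1U_0(e)=0$, we get $U_0(e)=N$. Thus
$$U=J\oplus H\oplus N,\qquad H:=U_{1/2}(e).$$
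The algebra $J$ is formally real, because squares lie in $P$ and $J\cap N=0$. So it is Euclidean. The eigenvalues of $p_1$ are positive, so $p_1=\exp v$ for some $v\in J$. Consequently
$$e+n=\exp(-L_v)p\in\Omega.\tag{3}$$

**The module $H$.** By (J1), $\rho(u)=2L_u|_H$ is a representation of $J$. Let $h\in H$. Then $h^2\in J+N$, so $h^3\in H$ and $h(eh^2)=h^3$. Differentiating $v^2v^2=vv^3$ at $v=h$ in the direction $e$ gives
$$2h^3=eh^3+h(eh^2)+h^3=\tfrac52h^3 .$$
So $h^3=0$ and $(h^2)^2=0$. Hence $HH\subset N$.

For $u\in J$, the identity in (J1) applied to $u,e,h$ reads $[L_u,L_h]=2[L_e,L_{uh}]$. Applied to $h'\in H$, it gives
$$h(uh')=(uh)h'.\tag{4}$$
Fix $\xi_0$ in the interior of $\operatorname{conv}E$. Then $\langle h,h'\rangle=4(hh')(\xi_0)$ is an inner product on $H$, and each $\rho(u)$ is symmetric by (4).

**The remaining coordinates.** Any $f\in W$ can be changed by an element of $J\oplus H$ so that $ef\in N$. We claim that then $ef=0$. Let $\xi_t$ be the backward flow of $Z_e$ from $\xi\in E$. As $t\to\infty$, the value $e(\xi_t)$ tends to $0$, $(ef)(\xi_t)$ is constant, and $(f^2)(\xi_t)$ is bounded because $f^2\in U$. The Cauchy–Schwarz inequality $|(ef)(\xi_t)|^2\le e(\xi_t)\cdot(f^2)(\xi_t)$ proves the claim. So $W=U\oplus Y$ with $eY=0$.

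For $\eta\in Y$, the operator $D_\eta=L_\eta|_U\in\mathfrak g$ kills $e$ and $N$. Hence $q_{D_\eta}(e+n,e+n)=0$. By (3) and Lemma 7(c), $D_\eta$ is a derivation of $U$. It commutes with $L_e$, so it preserves $J$ and $H$.

Write $N=\mathbb R1\oplus N'$. Evaluating $J,H,N',Y$ at $\xi$ gives affine coordinates $(x,z,w,y)$; for instance, $\langle x,u\rangle=u(\xi)$. Define $\Sigma$ by $\langle\Sigma(w)h,h'\rangle=4(hh')(\xi)$. It equals $I$ at $\xi_0$, and it commutes with $\rho$ by (4). The derivation rule on $JH$ and $HH$ gives the required properties of $D_\eta$. The multiplication table is
$$uh=\tfrac12\rho(u)h,\quad hh'=\tfrac14\langle\Sigma(w)h,h'\rangle,\quad \eta u=D_\eta u,\quad \eta h=D_\eta h,\quad YY\subset U,\quad NW=0.\tag{5}$$
Together with the product of $J$, this is exactly (1).

## 4. The geometry

The next computations hold for any $a$ in Jordan form. In that generality $N$ denotes the affine functions of $w$. For $\Sigma(w)\ge0$ and $z=\Sigma(w)k$, the first three terms of (1) equal
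$$4\langle s,u^2\rangle+\big|\Sigma(w)^{1/2}(h+2\rho(u)k)\big|^2.\tag{6}$$
If $a(\xi)\ge0$, then $\Sigma(w)\ge0$. Taking $u=e$ and $h\in\ker\Sigma(w)$ gives $z\in\operatorname{ran}\Sigma(w)$, and then (6) gives $s\in J_+$. So $\{a\ge0\}\subset S$.

Let $f=v+h+n+\eta$ and $D=D_\eta$. By (5), the flow of $Z_f$ satisfies
$$\dot w=0,\qquad \dot z=\tfrac12\rho(v)z+\tfrac14\Sigma h-Dz,\qquad \langle\dot x,u\rangle=\langle vx-Dx,u\rangle+\tfrac12\langle z,\rho(u)h\rangle .$$
We have $2\rho(uv)=\rho(u)\rho(v)+\rho(v)\rho(u)$ and
$$\langle\rho(Du)\Sigma k,k\rangle=2\langle D\rho(u)k,\Sigma k\rangle.\tag{7}$$
Hence, on $S$, these equations are solved by
$$\dot w=0,\qquad \dot k=\tfrac12\rho(v)k+\tfrac14h-Dk,\qquad \dot s=vs-Ds.\tag{8}$$
By (J2), the flows preserve $S$, $w$ and the ranks $r_i$. The flows of the $Z_h$ translate $k$ arbitrarily and fix $s$. Those of the $Z_v$ move $s$ through all elements with the same ranks. Therefore every $S(C)$ satisfies (T), and for $m=0$ the orbits are the strata of Theorem 3.

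**End of the proof of Theorem 1.** Use the coordinates of Section 3. Then $\overline{\operatorname{conv}}\,E=E'\times\mathbb R^m\subset S$, where $E'$ contains no line. This set is invariant under the flows, since they are affine.

If $(x,z,w)\in E'$, then (8) gives $(ts,0,w)\in E'$ for all $t>0$, hence $(0,0,w)\in E'$. So the projection $C$ of $E'$ equals $\{w:(0,0,w)\in E'\}$. It is closed and convex, has non-empty interior, and contains no line. It is a base because $\Sigma\ge0$ on $C$ and $\Sigma=I$ at one of its points.

Since $E'$ has interior points, it has a point with invertible $s$. By (8), $E'$ contains $J_+\times\{0\}\times\{w\}$ for the corresponding $w$. So $J_+\times\{0\}\times\{0\}$ lies in the recession cone of $E'$, and $E'\supset J_+\times\{0\}\times C$. Translating $k$ gives all of $S(C)$. ∎

## 5. The drift

**Lemma 9.** Let $a$ be in Jordan form, let $a\ge0$ on $E$, and assume (T). If $F|_E$ has a local minimum at $\xi$ and $\nu=dF(\xi)$, then
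$$\tfrac12\operatorname{tr}(a(\xi)F''(\xi))+\nu(\kappa(\xi))\ge0 .$$
Every inner normal $\nu$ comes from an $F$ for which equality holds.

*Proof.* Let $W_\xi=\{f\in W:Z_f(\xi)=0\}$. Choose $f_j$ forming an orthonormal basis of $W/W_\xi$ for the inner product $(ff')(\xi)$, and put $Z_j=Z_{f_j}$. Then $a(\xi)=4\sum Z_j(\xi)\otimes Z_j(\xi)$. Choose $g=u+h+n+\eta\in W$ with $dg=\nu$. We have
$$2\sum_jZ_j^2F(\xi)=\tfrac12\operatorname{tr}(aF'')(\xi)+2\sum_j\big(f_j(gf_j)\big)(\xi).\tag{9}$$
The left side is non-negative, because the flow lines through $\xi$ stay in $E$. We show that the last term equals $\nu(\kappa(\xi))$.

*The last sum is a trace.* The affine vector fields whose flows preserve $E$ form a Lie algebra, and $\nu$ annihilates their values at $\xi$. For $f'\in W_\xi$ and $f\in W$ this gives
$$\big(f(gf')\big)(\xi)=[Z_f,Z_{f'}]g(\xi)=0 .$$
So $L_g$ preserves $W_\xi$, and the sum is the trace of $L_g$ on $W/W_\xi$.

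The operator $L_g$ maps $W$ into $J\oplus H\oplus N$ and preserves $H\oplus N$. By (5) and (6), its trace is therefore
$$\operatorname{Tr}\big(L_u+D_\eta\ \text{on}\ J/J^0(s)\big)+\operatorname{Tr}\big(\tfrac12\rho(u)+D_\eta\ \text{on}\ H/\ker\Sigma(w)\big).\tag{10}$$
Both traces can be computed by compressing to orthogonal complements. The skew operator $D_\eta$ then contributes nothing. By (J3), the second trace is $\frac12\sum_i\mu_i(w)\langle u,e_i\rangle$.

*The first trace.* Let $c_i$ be the support idempotent of the $J_i$-component of $s$. Let $v\in J_i$ be obtained from that component by inverting its non-zero eigenvalues. Put $f=v-2\rho(v)k$. By (8), $Z_f(\xi)$ has $\dot k=0$ and $\dot s=c_i$. By (7), its $y$-component, paired with $\eta'$, is
$$\langle x,D_{\eta'}v\rangle-2\langle z,D_{\eta'}\rho(v)k\rangle=\langle s,D_{\eta'}v\rangle=0 .$$
The last equality holds because $s$ and $v$ lie in the span of one Jordan frame, and a derivation maps each idempotent into its Peirce $\frac12$-space. So $Z_f(\xi)=(c_i,0,0,0)$, and hence $\langle u,c_i\rangle=0$.

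Thus the projections of $u$ to $J_i$ and to $J_i\cap J^0(s)$ have the same Jordan trace $\langle u,e_i\rangle$. Apply (J3) to both algebras and subtract. The first trace in (10) is $\frac12\sum_id_ir_i\langle u,e_i\rangle$. This proves the inequality.

*Equality.* Let $M$ be an affine subspace through $\xi$ complementary to the linearly independent vectors $Z_j(\xi)$. The map $(t,\xi')\mapsto\exp(\sum t_jZ_j)\xi'$, with $\xi'\in M$, is a local diffeomorphism. Define $\widetilde F(\exp(\sum t_jZ_j)\xi')=F(\xi')$. By (T), $\widetilde F|_E$ has a local minimum at $\xi$. Its differential is $\nu$, since $\nu(Z_j(\xi))=0$. The left side of (9) vanishes for $\widetilde F$. ∎

For diffusions, Lemma 6, Section 3 and Lemma 9 show that **(MP) is equivalent to the conditions of Theorem 3**.

**Proposition 10.** For convex $E$, (MP) is equivalent to conditions 1–3 of Theorem 2.

*Proof.* *Sufficiency.* Condition 1 gives (T). Let $F$ and $\xi$ be as in (MP), and put $\nu=dF(\xi)$. Then $\ell=\nu(\cdot-\xi)\ge0$ on $E$, and at $\xi$,
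$$\begin{aligned}\mathcal AF={}&\big[\tfrac12\operatorname{tr}(aF'')+\nu(\kappa(\xi))\big]+\nu\big(\kappa_*-\kappa(\xi)\big)+\Big[\nu(b-\kappa_*)-\int\nu(\chi)\,dK\Big]\\&+\int\big(F(\xi+\zeta)-F(\xi)\big)\,dK-\gamma F(\xi).\end{aligned}$$
Consider the second term. Each $e_i$ is a recession direction, so $\nu(e_i)\ge0$. Its coefficient in $\kappa_*-\kappa(\xi)$ is non-negative unless $r_i=n_i$. In that case $\xi\pm\varepsilon e_i\in E$ for small $\varepsilon$, so $\nu(e_i)=0$. Hence the second term is non-negative. So are the others, by Lemma 9, condition 3, condition 2 and $F(\xi)\le0$.

*Necessity of 1 and 2.* Condition 1 was proved in Sections 2–4. Applying (MP) to functions $F\le0$ supported off $E$ shows that $K(\xi,\cdot)$ is carried by $E-\xi$. Since $K$ is affine and non-negative, $K(\xi',\cdot)\ll K(\xi,\cdot)$ for every $\xi'\in E$ and every interior point $\xi$. So each $\zeta$ in the support of $K(\xi',\cdot)$ satisfies $\zeta+\operatorname{int}E\subset E$. This is condition 2.

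*Necessity of 3.* Let $\ell\ge0$ on $E$ with $\ell(\xi)=0$. Take $F$ giving equality in Lemma 9 for $\nu=d\ell$, with $F(\xi)=0$. Apply (MP) to $\theta F$, where $0\le\theta\le1$ equals $1$ near $\xi$ and is supported within distance $\varepsilon$ of $\xi$. Since $F(\xi+\zeta)\le\nu(\zeta)+M|\zeta|^2$ for small $\zeta$, we get
$$\int_{|\zeta|\ge\varepsilon}\nu(\chi)\,dK\le\nu(b(\xi)-\kappa(\xi))+M\int_{|\zeta|<\varepsilon}|\zeta|^2\,dK .$$
Now $\nu\ge0$ on the recession cone, so letting $\varepsilon\to0$ gives
$$\int d\ell(\chi)\,K(\xi,d\zeta)\le d\ell\big(b(\xi)-\kappa(\xi)\big).\tag{11}$$

It remains to replace $\kappa(\xi)$ by $\kappa_*$. For $u\in J_+$ and $k_0\in H$, define the affine function
$$\ell_{u,k_0}=\langle u,x\rangle-2\langle\rho(u)k_0,z\rangle+\langle\rho(u)\Sigma(w)k_0,k_0\rangle .$$
On $S$ it equals $\langle u,s\rangle+\langle\rho(u)\Sigma(w)(k-k_0),k-k_0\rangle\ge0$. In particular, $\langle u,s\rangle=\min_{k_0}\ell_{u,k_0}$ is concave on $S$.

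Write $\ell=\langle u,x\rangle+\langle h,z\rangle+n(w)$. Varying $s$ shows that $u\in J_+$. Varying $k\in\ker\rho(u)$ at an interior $w$ shows that $h\perp\ker\rho(u)$. Hence $\ell=\ell_{u,k_0}+n_0(w)$ for some $k_0$. Taking $s=0$ and $k=k_0$ shows that $n_0\ge0$ on $C$.

Condition 3 is additive in $\ell$, and for $n_0$ it coincides with (11). By the spectral theorem, it therefore suffices to treat $\ell=\ell_{c,k_0}$, where $c\in J_i$ is a primitive idempotent.

Choose $\xi_1\in E$ with $w$ interior, $k=k_0$ and $s=e-c$. Put $\xi_t=(1-t)\xi+t\xi_1$ for $0<t\le1$. Then $\ell(\xi_t)=0$, so $\langle c,s(\xi_t)\rangle=0$. By concavity, $s(\xi_t)-t(e-c)\in J_+$. Hence $r_i(\xi_t)=n_i-1$. Also $\Sigma$ is invertible at $\xi_t$, so $d\ell(\kappa(\xi_t))=d\ell(\kappa_*)$. Apply (11) at $\xi_t$, use $K(\xi_t,\cdot)\ge(1-t)K(\xi,\cdot)$, and let $t\to0$. ∎

## 6. Construction of the process

To finish Theorems 2 and 3, we show that (MP) implies admissibility in both settings. We use two results from [EK, Theorems 4.5.4 and 4.4.2].

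- A densely defined operator on $C_0(E)$ satisfying (MP) has a solution to its martingale problem in the one-point compactification, for every initial law.
- If the one-dimensional distributions of solutions are determined by the initial law, then the solution is unique and Markov.

All functions are set to $0$ at the cemetery point.

### Convex state spaces

Fix $p\in\Omega$ and an interior point $\xi_0$. Every element of $U$ is $O(p)$ on $E$. In particular, $a$ and $\gamma$ are $O(p)$. Since $\{g\in P:g(\xi_0)=1\}$ is compact, also $K(\xi,\cdot)\le Mp(\xi)K(\xi_0,\cdot)$ for a constant $M$.

Jumps do not decrease $p$. So for $F\in C_c^\infty$, the function $\mathcal AF$ vanishes where $p$ is large. The bound on $K$ then gives $\mathcal AF\in C_0(E)$. Let $X$ be any solution of the martingale problem.

Put $Bf=df(b)$ for $f\in W$. Each $f\in\Omega$ attains its minimum on $E$, and the set of minimizers is invariant under translation along the lines in $E$. By condition 3, $Bf$ is bounded below on this set, so it is constant along those lines. Hence $BU\subset U$.

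Let
$$T=\{f\in W_{\mathbb C}:-\operatorname{Re}f\in\Omega+\mathbb R\},\qquad R(f)=e^{-f}\mathcal Ae^{f}\in W_{\mathbb C}.$$
The map $R$ depends only on $df$. It is continuous on $T$ and holomorphic in the directions of $U_{\mathbb C}$, and $R(f)-Bf\in U_{\mathbb C}$. So the Riccati equation
$$\dot\psi_t=R(\psi_t),\qquad\psi_0=f,$$
is linear modulo $U_{\mathbb C}$ and locally Lipschitz along $U_{\mathbb C}$. It has a unique maximal solution $\psi_t(f)$ in $T$. Its lifetime $t_+(f)$ is positive and lower semicontinuous in $f$.

**Step 1: the transform formula.** Let $F(s,\cdot)=\exp f_s$, where $f_s$, $0\le s\le t$, is a $C^1$ curve in $T$. Let $\theta_n=\theta(\cdot/n)$, with $\theta\ge0$ a cutoff equal to $1$ near $0$. The commutator $\mathcal A(\theta_nF)-\theta_n\mathcal AF$ tends to $0$ pointwise. It is $O(p|F|)$ uniformly in $n$, by the bounds above and because $d\theta_n(b)$ is uniformly bounded. So it is bounded.

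Apply the martingale problem to $\theta_nF$ and let $n\to\infty$. We find $\mathbb E_\xi F(t,X_t)=F(0,\xi)$ if $(\partial_s+\mathcal A)F=0$. For real $F$, the same holds with $\le$ in both places. In particular,
$$\mathbb E_\xi\, e^{f(X_t)}=e^{\psi_t(f)(\xi)}\qquad(t<t_+(f)).\tag{12}$$

**Step 2: the solution stays away from the boundary of $T$.** For $0<\delta\le1$, the jump integrand in $R(-\delta p)$ is at most $\frac12\delta^2|dp(\zeta)|^21_{|\zeta|\le1}$. Hence $R(-\delta p)\le M\delta p$ on $E$, with $M$ independent of $\delta$. Step 1 gives
$$\mathbb E_\xi e^{-\delta p(X_t)}\le\exp(-\delta e^{-Mt}p(\xi)).$$
So if $\operatorname{Re}f\le M'-\delta p$, then $\operatorname{Re}\psi_t(f)\le M'-\delta e^{-Mt}p$.

It follows that if $t_+(f)<\infty$, then $d\psi_t(f)$ cannot converge as $t\uparrow t_+(f)$. Otherwise $R(\psi_t)$ would converge, and $\psi_t$ would have a limit in $T$.

**Step 3: $t_+$ is constant on each set $T\cap(f+U_{\mathbb C})$.** Suppose $f_1$ lies in this set and $\tau=t_+(f)<t_+(f_1)$. Put $f_\lambda=f+\lambda(f_1-f)$. On the open convex set $\Lambda=\{\lambda\in\mathbb C:f_\lambda\in T\}$, the functions
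$$G_t(\lambda,\xi)=\mathbb E_\xi e^{f_\lambda(X_t)},\qquad t\le\tau,$$
are holomorphic and locally bounded, uniformly in $t$. Near $\lambda=1$ they are given by (12). By Vitali's theorem, $G_t\to G_\tau$ locally uniformly in $\lambda$ as $t\uparrow\tau$.

Let $\xi,\xi'\in E$ and $\xi_n=\xi+(\xi'-\xi)/n$. The identity
$$\frac{G_t(\lambda,\xi')}{G_t(\lambda,\xi)}=\left(\frac{G_t(\lambda,\xi_n)}{G_t(\lambda,\xi)}\right)^n$$
holds near $\lambda=1$, hence on $\Lambda$. A non-zero meromorphic function that is an $n$-th power for every $n$ has no zeros or poles.

Take a small circle around $0$ on which $G_\tau(\cdot,\xi)\ne0$. Cauchy's formula shows that the left side at $\lambda=0$ has a non-zero limit as $t\uparrow\tau$. This value is $\exp(d\psi_t(f)(\xi'-\xi))$, and the exponent is continuous in $t$. So the exponent converges. Since $\xi,\xi'$ were arbitrary, this contradicts Step 2.

**Step 4: $t_+=\infty$.** Suppose $\tau=t_+(f)<\infty$. By Step 3,
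$$\tau-t=t_+(\psi_t(f))=t_+\big(-p+i\,e^{tB}\operatorname{Im}f\big)\qquad(t<\tau).$$
By lower semicontinuity, the right side has a positive lower bound on $[0,\tau]$. This is a contradiction.

So (12) holds for all $t$, and it determines the law of $X_t$. The same computation applies to any initial law. Hence $X$ is unique and Markov.

**Step 5: $X$ is affine.** For $0<\delta\le1$ we have $\psi_t(-p)\le\psi_t(-\delta p)\le0$ on $E$. For bounded $t$, these functions lie in a bounded subset of $-P$, on which $R$ is bounded. So their monotone limit as $\delta\downarrow0$ is affine in $\xi$ and locally Lipschitz in $t$. Thus $\mathbb P_\xi(X_t\in E)$ is continuous in $(t,\xi)$. Together with (12) and Lévy's theorem, this shows that the transition kernel is weakly continuous in $(t,\xi)$.

Now let $\operatorname{Re}f$ be bounded above on $E$, and put $G(\xi)=\mathbb E_\xi e^{f(X_t)}$. This function is continuous. Approximating $f$ by $f-\delta p\in T$ gives $G(\xi)G(\xi')=G(\frac{\xi+\xi'}2)^2$. On a convex set, such a function is either zero or the exponential of an affine function. So $X$ is affine, and it has the given parameters.

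Any other affine process with these parameters solves the same Riccati equation in $T$, and so has the same law. Theorem 2 is proved. ∎

### Diffusions on arbitrary state spaces

Assume (MP), with $K=0$ and $\gamma=0$. The martingale problem has a solution $X$. Since $\mathcal A$ is a diffusion operator with coefficients of linear growth, $X$ is continuous and does not explode, and its mean solves $\dot\xi=b(\xi)$.

The forward flow of $b$ therefore maps $E$ into $\widehat E=\overline{\operatorname{conv}}\,E$. Being affine, it maps $\widehat E$ into itself. By Sections 2–4 and Theorem 2, $(a,b+\kappa_*,0,0)$ defines an affine diffusion $\widehat X$ on $\widehat E$.

The Riccati equation of $\widehat X$ is polynomial. We claim that it has a global solution whenever $\operatorname{Re}f$ is bounded above on $E$. Suppose the solution blows up at $\tau<\infty$. Formula (12) holds for $t<\tau$, by approximation from $T$. Since $R(\delta p)\le M\delta p$ for $0<\delta\le1$, the process $\exp(e^{-Mt}p(\widehat X_t))$ is a supermartingale. So the argument of Step 3 applies to $f_\lambda=f-\lambda p$ on $\Lambda=\{\operatorname{Re}\lambda>-e^{-M\tau}\}$. It shows that $d\psi_t(f)$, and hence $\psi_t(f)$, converges as $t\uparrow\tau$. This proves the claim.

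The Riccati solutions for $(a,b)$ and $(a,b+\kappa_*)$ differ only in their constant terms. So the solution for $(a,b)$ is also global, and its real part is bounded above on $E$, locally uniformly in time. By Itô's formula, $\exp(\psi_{t-s}(f)(X_s))$ is a bounded martingale on $[0,t]$. This gives (12) for $X$, and with it uniqueness, the Markov property and the affine property. Theorem 3 is proved. ∎

## 7. Proofs of the corollaries

**Corollary 4.** The set $O=\{a>0\}$ is open and convex. The fields $Z_f$ span $V$ at each of its points, so by (T) the non-empty set $E\cap O$ is open. It is also closed in $O$. Hence $E\supset\overline O=\{a\ge0\}\supset E$, and $E$ is convex. Non-degeneracy forces $l=0$, so $\Sigma=I$ and Theorem 1 gives the stated form.

Conversely, take $\Sigma=I$, $D=0$, $\Theta[\eta]=|\eta|^2$ and $b=\kappa_*$ in Theorem 2.

Since $\operatorname{tr}Q(z)=|z|^2$, the recession cone of this set is $J_+\times\{0\}\times\mathbb R^m$. So the set is affinely isomorphic to a proper cone exactly when $H=0$ and $m=0$. The cones $J_+$ are precisely the closed symmetric cones [FK]. ∎

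**Corollary 5.** The hypotheses give $l=m=0$ and $\Sigma=I$. By (T), $E=\{\xi\in S:r(\xi)\in\mathcal R\}$ for a set $\mathcal R$ of rank vectors. Since $E$ is closed, $\mathcal R$ is closed under lowering coordinates.

Let $r\in\mathcal R$ with $r_i<n_i$. Call $(r,i)$ *blocked* if raising $r_i$ by one leaves $\mathcal R$. Given a primitive idempotent $c\in J_i$, choose $s\in J_+$ with ranks $r$ and $\langle c,s\rangle=0$. Then $\nu=\langle c,\cdot\rangle$ is an inner normal at $(s,0)$.

If $(r,i)$ is blocked, then $r_i$ is constant on $E$ near this point, because ranks are lower semicontinuous. So $E$ lies locally in a manifold whose tangent space is annihilated by $\nu$, and $-\nu$ is an inner normal too. Applying (D) and scaling $s$ to $0$ gives
$$\langle c,b(0)\rangle\ge d_ir_i+\mu_i,\qquad\text{with equality if }(r,i)\text{ is blocked.}\tag{13}$$

Let $I$ be the set of $i$ for which some $(r,i)$ with $r_i\le n_i-2$ is blocked, and put $\delta_i=r_i$. For such $i$ we have $d_i>0$. So (13) determines the $J_i$-component of $b(0)$. It also shows that coordinate $i$ can be blocked only at $\delta_i$, and that it never exceeds $\delta_i$. For $i\notin I$ put $\delta_i=n_i-1$. Every coordinate can then be raised freely up to $\delta_i$, so $\mathcal R$ has the stated form.

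Conversely, take $b=\sum_i(d_i\delta_i+\mu_i)e_i$, so that $b-\kappa(\xi)=\sum_id_i(\delta_i-r_i)e_i$. Let $\nu$ be an inner normal at $\xi$. If $r_i<\delta_i$, then $\xi+tc\in E$ for all $t\ge0$ and all primitive $c\in J_i$, so $\nu(e_i)\ge0$. If $r_i>\delta_i$, then $r_i=n_i$ and $\nu(e_i)=0$. Thus (D) holds, and Theorem 3 applies. ∎
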